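\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem*{thmmain}{Main Theorem}
\newtheorem*{thmrefl}{Reflection Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Combination theorems for affine manifolds]
{Combination theorems for complete affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is {\em affinely proper\/} if it acts faithfully and properly
on some $\R^n$ by affine transformations. We show that free products,
and more generally graph products, of affinely proper groups are
affinely proper. Every affinely proper group with a finite classifying
space is a retract of an affinely proper group which is the fundamental
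group of a closed aspherical manifold. We also determine exactly which
doubles over normal subgroups are affinely proper. All three results
come from proper affine deformations of infinitely generated
right-angled reflection groups, built so that they extend to a
prescribed group of symmetries.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A {\em complete affine manifold\/} is a quotient $\R^n/\Gamma$, where
$\Gamma$ is a discrete group of affine transformations acting freely
and properly. Call an abstract group {\em affinely proper\/} if it
admits a faithful, properly discontinuous affine action on some $\R^n$.
The torsion-free affinely proper groups are exactly the fundamental
groups of complete affine manifolds.

Which groups are these? Milnor \cite{Milnor} showed that virtually
polycyclic groups occur, and asked whether any others do. Margulis
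\cite{Margulis} answered with proper actions of free groups on $\R^3$.
Drumm \cite{Drumm} obtained such actions from a combination theorem for
crooked planes. Charette, Drumm and Goldman \cite{CDG} used crooked
planes to describe all proper affine deformations of a two-holed
projective plane, and Danciger, Gu\'eritaud and Kassel \cite{DGKarc}
treated all convex cocompact surfaces. The latter authors then proved
that finitely generated right-angled Coxeter groups, and hence
virtually special groups, are affinely proper \cite{DGK}. See
\cite{DDGS,Canary} for surveys.

Thus the classical examples come from two sources: polycyclic groups,
and groups acting specially on cube complexes. One can multiply
examples of the two kinds, but these constructions give no way to
combine them freely. Consider the free product of $\Z$ with the integer
Heisenberg group. It is not virtually special, because it has a
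distorted cyclic subgroup, and it has no nontrivial solvable normal
subgroup. We know of no published proper affine action of this group.

The difficulty is that properness does not follow from discreteness of
the linear part. In dimension three, two cyclic groups whose Margulis
invariants have opposite signs never generate a proper action, however
their linear parts are placed \cite{Margulis}. A combination theorem for
arbitrary factors must produce a positivity which the given actions of
the factors need not have.

Recall that the {\em graph product\/} of groups $G_v$, indexed by the
vertices of a finite simplicial graph, is their free product modulo the
relations that $G_v$ and $G_w$ commute when $v$ and $w$ are adjacent.

\begin{thmmain}\ 
\begin{enumerate}
\item A graph product is affinely proper if and only if its vertex
groups are. In particular, the free product of two affinely proper
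groups is affinely proper.
\item Every affinely proper group with a finite classifying space is a
retract of the fundamental group of a closed aspherical manifold $M$
such that $\pi_1(M)$ is affinely proper.
\item Let $N$ be a normal subgroup of $\Gamma$. The double
$\Gamma *_N \Gamma$ is affinely proper if and only if $\Gamma$ is
affinely proper and $\Gamma/N$ is isomorphic to a discrete subgroup of
some $\GL(d,\R)$.
\end{enumerate}
\end{thmmain}

With vertex groups $\Z/2$, part (1) recovers the existence statement of
\cite{DGK}, in a larger dimension. In part (3) the quotient $\Gamma/N$
need not be affinely proper. For instance, $\Gamma$ may be free and
$\Gamma/N$ may be $\SL(3,\Z)$. Theorem~\ref{thm:cubes} gives a relative
form of the result of \cite{DGK} for special groups, in which only a
normal subgroup is required to act specially.

The proofs rest on one construction. Let $\Theta$ be a simplicial
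graph, possibly infinite, on which a group $Q$ acts, and let $W$ be the
right-angled Coxeter group of $\Theta$. A {\em Cartan kernel\/} is a
$Q$-invariant symmetric matrix of finite rank, indexed by the vertices,
which equals $-1$ on the diagonal, vanishes on edges, and is at least
$1$ elsewhere.

\begin{thmrefl}
Suppose $\Theta$ has a Cartan kernel. Then $W\rtimes Q$ has a
finite-dimensional affine action whose restriction to $W$ is faithful
and proper. Consequently $W\rtimes Q$ is affinely proper if and only if
$Q$ is.
\end{thmrefl}

The linear representation involved is that of Tits and Vinberg
\cite{Vinberg}, written as the numbers game of Mozes \cite{Mozes}.
Viewing an affine deformation as an infinitesimal deformation of the
linear part goes back to Goldman and Margulis \cite{GM}, and the idea of
differentiating a Cartan matrix is from \cite{DGK}. Two points are
different here. First, $W$ is infinitely generated, so infinitely many
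of its elements have bounded word length. To make these act properly we
deform the Cartan matrix at a rate {\em quadratic\/} in its entries.
Second, we do not use contracting vector fields. Properness follows from
Jensen's inequality, applied to a polynomial with nonnegative
coefficients.

Weaker conclusions were known for several of these constructions.
Linearity of free products and of certain amalgams is classical
\cite{Shalen}. Linearity of graph products is due to Berlai and de la
Nuez Gonz\'alez \cite{BN}. Discrete representations of free products are
constructed in \cite{DGKcomb}.

We do not obtain a complete answer to Milnor's question, and we make no
progress on Auslander's conjecture that the cocompact examples are
virtually polycyclic (see \cite{AMS}). The dimensions of our actions are
large, and we do not determine the topology of their quotients.

\section{Graphs with symmetry}

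This section sets up Cartan kernels and gives a criterion for their
existence.

\subsection{Kernels}

Let $\Theta$ be a simplicial graph with nonempty vertex set $S$. Two
vertices are {\em remote\/} if they are distinct and not adjacent. The
right-angled Coxeter group of $\Theta$ is
$$
W=\big\langle\, r_x\ (x\in S)\ \big|\ r_x^2=1,\
r_xr_y=r_yr_x \text{ for $x,y$ adjacent}\,\big\rangle .
$$
Let $Q$ act on $\Theta$ by automorphisms. It acts on $W$ by
$g r_x g^{-1}=r_{gx}$.

A {\em kernel\/} is a function $p\colon S\times S\to\R$. It has
{\em finite rank\/} if its columns $p(\cdot,y)$ span a
finite-dimensional space, or equivalently if it is a finite sum of
functions $f(x)g(y)$. Transposes, sums and pointwise products of kernels
of finite rank have finite rank.

\begin{defn}
A {\em Cartan kernel\/} is a symmetric $Q$-invariant kernel $p$ of
finite rank such that $p(x,x)=-1$ for all $x$, $p(x,y)=0$ for adjacent
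$x,y$, and $p(x,y)\ge1$ for remote $x,y$.
\end{defn}

The restriction of $p$ to a clique is minus the identity matrix. Hence
the size of a clique is at most the rank of $p$.

\begin{lemma}\label{lem:rank}
Let $b$ be a symmetric kernel of finite rank on a set $S$, with
$b(x,x)=-2$ and $b(x,y)\ge0$ for $x\ne y$. Let $E_0$ be the span of its
columns, and let $F\subset S$ be a finite set whose columns span $E_0$.
For $f\in E_0$ put $\|f\|=\sum_{z\in F}|f(z)|$.
\begin{enumerate}
\item This is a norm, and there is a constant $C$ with
$$
|f(x)|\le C\,\|f\|\,\|b(\cdot,x)\|\qquad(f\in E_0,\ x\in S).
$$
\item For each $R$, only finitely many $x$ satisfy
$\|b(\cdot,x)\|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a linear right inverse of the surjection $\R^F\to E_0$ which
sends $s$ to $\sum_z s_z\,b(\cdot,z)$. Let $s(x)$ be the image of
$b(\cdot,x)$ under this inverse. By the symmetry of $b$, the identity
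$$
f(x)=\sum_{z\in F}s_z(x)f(z)
$$
holds for every column $f$, and hence for every $f\in E_0$. So
$\|\cdot\|$ is a norm. Since $s(x)$ depends linearly on $b(\cdot,x)$,
the inequality in (1) follows.

For $x\ne y$, apply (1) to $f=b(\cdot,y)-b(\cdot,x)$:
$$
2\le|b(x,y)-b(x,x)|\le C\,\|b(\cdot,y)-b(\cdot,x)\|\,\|b(\cdot,x)\| .
$$
The columns of norm at most $R$ are therefore uniformly separated,
which proves (2).
\end{proof}

\subsection{Constructing Cartan kernels}

Call a group {\em discrete linear\/} if it is isomorphic to a discrete
subgroup of some $\GL(d,\R)$. Every affinely proper group is discrete
linear, since the affine group of $\R^n$ is a subgroup of
$\GL(n+1,\R)$.

\begin{lemma}\label{lem:kernel}
Suppose that $Q$ has finitely many orbits of vertices and of edges in
$\Theta$, and that all vertex stabilizers are normal in $Q$. Suppose
also that $Q/NN'$ is discrete linear for any two vertex stabilizers
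$N,N'$, possibly equal. Then $\Theta$ has a Cartan kernel.
\end{lemma}

\begin{proof}
Choose a base point in each orbit. Let $x_0,y_0$ be two base points,
possibly equal, with stabilizers $N,N'$. Realize $D=Q/NN'$ as a discrete
group of matrices. The map
$$
(gx_0,\,g'y_0)\longmapsto g^{-1}g'\in D
$$
identifies the set of $Q$-orbits in $Qx_0\times Qy_0$ with $D$. A
polynomial in the matrix entries on $D$ defines an invariant kernel of
finite rank on $Qx_0\times Qy_0$, because each entry of $g^{-1}g'$ has
finite rank.

Let $\Phi\subset D$ be the finite set corresponding to pairs which are
equal or adjacent. By interpolation, choose a polynomial $h$ which takes
the value $-1$ at the point of $\Phi$ corresponding to equal pairs, if
there is one, and vanishes on the rest of $\Phi$. Put
$$
q(g)=\prod_{a\in\Phi}|g-a|^2,
$$
where $|\cdot|$ is the Euclidean norm on matrices. As $D$ is discrete,
there is $C>0$ with $Cq\ge2$ on $D\setminus\Phi$. The polynomial
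$$
h+C(1+h^2)\,q
$$
agrees with $h$ on $\Phi$ and is at least $h+2(1+h^2)\ge1$ on
$D\setminus\Phi$.

Doing this for each ordered pair of orbits gives a kernel $f$ with all
the required properties except perhaps symmetry. Then
$$
p(x,y)=f(x,y)+f(y,x)+f(x,y)f(y,x)
$$
is a Cartan kernel.
\end{proof}

Normality of the stabilizers is not necessary. Let $\mathcal O$ be the
ring of integers of a number field, with unit group $U$ and norm
$\mathrm{Nm}$. The polycyclic group $Q=\mathcal O\rtimes U$ acts on the
graph with vertex set $\mathcal O$ and no edges, and
$$
p(x,y)=2\,\mathrm{Nm}(x-y)^2-1
$$
is a Cartan kernel.

\section{The reflection representation}\label{sec:rep}

We now fix a Cartan kernel $p$. From it we build a representation of
$W\rtimes Q$ over the dual numbers, and we show that the matrix
coefficients of $W$ are governed by polynomials with nonnegative
coefficients.

\subsection{Two kernels}

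Let $S^+=S\sqcup\{*\}$, where $*$ is fixed by $Q$ and remote from every
vertex. Extend $p$ by $p(*,*)=-1$ and $p(*,x)=p(x,*)=1$ for $x\in S$.
The extension is again a Cartan kernel. We do not add a generator for
$*$ to $W$.

Let $\omega$ be the largest size of a clique in $\Theta$, and put
$L=8^{\omega}$. Define symmetric invariant kernels of finite rank on
$S^+$ by
$$
b=2p+L\,p(p+1),\qquad c=b^2\,p(p+1).
$$
Their values are as follows:
\begin{itemize}
\item on the diagonal, $b=-2$ and $c=0$;
\item on adjacent pairs, $b=c=0$;
\item on remote pairs, $b=2+u$ with $u\ge2L$, and $c\ge b^2\ge u^2$.
\end{itemize}

Let $E_0$ be the span of the columns of $b$, and let $E\supset E_0$ be
the span of the columns of $b$ and $c$. These are finite-dimensional
$Q$-invariant spaces of functions on $S^+$. Choose a finite set
$F\subset S^+$ which contains $*$ and whose $b$-columns span $E_0$. Give
$E_0$ the norm of Lemma~\ref{lem:rank}, and put
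$$
a=\sum_{z\in F}b(\cdot,z),\qquad a'=\sum_{z\in F}c(\cdot,z).
$$
For every $x\in S$,
\begin{equation}\label{eq:a}
a(x)\ge2L,\qquad \|b(\cdot,x)\|\le2a(x),\qquad
a'(x)\ge\frac{a(x)^2}{|F|}.
\end{equation}
Indeed, the sum defining $a(x)$ has a term $b(x,*)=2+2L$ and at most one
negative term, which is $-2$. This gives the first inequality, and also
$\|b(\cdot,x)\|\le a(x)+4\le2a(x)$. The third inequality is the
Cauchy--Schwarz inequality, applied to the terms with $z$ remote from
$x$.

\subsection{The representation}

Let $\R[\eps]$ denote the dual numbers, so that $\eps^2=0$, and put
$\beta=b+\eps c$. Regard $E[\eps]=E\oplus\eps E$ as a space of functions
$S^+\to\R[\eps]$. For $y\in S$ and $g\in Q$ define
\begin{equation}\label{eq:rho}
\rho(r_y)f=f+f(y)\,\beta(\cdot,y),\qquad
\big(\rho(g)f\big)(x)=f(g^{-1}x).
\end{equation}
Since $\beta(y,y)=-2$, the map $\rho(r_y)$ is an involution. If $x$ and
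$y$ are adjacent then $\beta(x,y)=0$, so $\rho(r_x)$ and $\rho(r_y)$
commute. The invariance of $\beta$ gives
$\rho(g)\rho(r_y)\rho(g)^{-1}=\rho(r_{gy})$. Thus $\rho$ is a
representation of $W\rtimes Q$ on the real vector space $E[\eps]$.

It preserves the flag
\begin{equation}\label{eq:flag}
0\ \subset\ \eps E_0\ \subset\ \eps E\ \subset\ E_0+\eps E\
\subset\ E[\eps].
\end{equation}
The successive quotients are $E_0$, $E/E_0$, $E_0$ and $E/E_0$. The
group $W$ acts trivially on both copies of $E/E_0$. On both copies of
$E_0$ it acts by
$$
\sigma_0(r_y)f=f+f(y)\,b(\cdot,y).
$$

\subsection{Positivity}

A sequence $x_1,\dots,x_k$ in $S$ is {\em reduced\/} if between any two
equal terms there is a term remote from them. Every element of $W$ can
be written as
$$
w=r_{x_k}\cdots r_{x_1}
$$
for a reduced sequence (Lemma~\ref{lem:reduced}). Fix a reduced sequence
with $k\ge1$. Iterating \eqref{eq:rho} gives
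\begin{equation}\label{eq:iterate}
\rho(w)f=f+\sum_{j=1}^k d_j\,\beta(\cdot,x_j),\qquad
d_j=f(x_j)+\sum_{i<j}\beta(x_j,x_i)\,d_i .
\end{equation}

We study this recursion with indeterminate coefficients. Introduce a
variable $A_x$ for each vertex $x$, and a variable $U_{xy}=U_{yx}$ for
each remote pair. Let $B(x,y)$ be $-2$, $0$ or $2+U_{xy}$ according as
$x,y$ are equal, adjacent or remote. Define polynomials
$$
D_j=A_{x_j}+\sum_{i<j}B(x_j,x_i)\,D_i .
$$
Each $D_j$ is linear and homogeneous in the variables $A_x$. Write
$P\succeq P'$ if all coefficients of $P-P'$ are nonnegative.

\begin{lemma}\label{lem:positive}
For every $j$ we have $D_j\succeq A_{x_j}$. If $l<j$ and $x_l$ is remote
from $x_j$, then $D_j\succeq(1+U_{x_jx_l})\,D_l$.
\end{lemma}

\begin{proof}
We use induction on $j$. If $x_j$ has not occurred before, every term in
the definition of $D_j$ has nonnegative coefficients, and both claims
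are clear.

Otherwise let $i<j$ be the last index with $x_i=x_j$. In the definition
of $D_j$, the term $A_{x_j}$ and the terms of index less than $i$ add up
to $D_i$. Therefore
$$
D_j=-D_i+\sum_{i<l<j}B(x_j,x_l)\,D_l,
$$
and all terms of this sum have nonnegative coefficients. Since the
sequence is reduced, some $x_l$ with $i<l<j$ is remote from $x_j$. For
every such $l$, induction gives $D_l\succeq D_i$, and so
$$
D_j\ \succeq\ (2+U_{x_jx_l})D_l-D_i\ \succeq\ (1+U_{x_jx_l})D_l\
\succeq\ D_i .
$$
This proves the second claim for $l>i$. The first claim, and the second
claim for $l<i$, follow from $D_j\succeq D_i$ and the same claims for
$D_i$.
\end{proof}

In particular the polynomial
$$
M=\sum_{j=1}^k A_{x_j}D_j
$$
has nonnegative coefficients. Let $\zeta$ be the point with coordinates
$A_x=a(x)$ and $U_{xy}=u(x,y)$. Let $\zeta'$ be the vector with
coordinates $a'(x)$ and $c(x,y)$. Define real numbers $\mu,\mu'$ by
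$$
M(\zeta+\eps\zeta')=\mu+\eps\mu' .
$$

These numbers come from a matrix coefficient of $\rho$. Put
$\alpha=a+\eps a'\in E[\eps]$ and $\lambda(f)=\sum_{z\in F}f(z)$. Then
$\lambda\big(\beta(\cdot,x)\big)=\alpha(x)$, so \eqref{eq:iterate} gives
\begin{equation}\label{eq:coefficient}
\lambda\big(\rho(w)\alpha\big)-\lambda(\alpha)=\mu+\eps\mu' .
\end{equation}
Hence $\mu=\mu(w)$ and $\mu'=\mu'(w)$ depend only on $w$. By
Lemma~\ref{lem:positive},
\begin{equation}\label{eq:mulower}
\mu(w)\ \ge\ \max_j a(x_j)^2\ \ge\ 1 .
\end{equation}
So $\rho(w)\ne1$. This shows that a nonempty reduced sequence represents
a nontrivial element of $W$, and that $\rho$ is faithful on $W$.

\section{Affine deformations}

We pass from $\rho$ to an affine action and prove the Reflection
Theorem. The ratio $\mu'/\mu$ is the derivative of the logarithm of a
matrix coefficient. It plays the role which the Margulis invariant plays
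in dimension three.

\subsection{Affine actions from invariant flags}

Let $\rho$ be a representation of a group $\Gamma$ which preserves a
flag in a finite-dimensional real vector space. In a basis adapted to
the flag, $\rho(\gamma)$ is block upper triangular. Let $\sigma(\gamma)$
be its block diagonal part. Then $\sigma$ is also a representation.

Let $\mathbb A$ be the affine space of block upper triangular matrices
whose diagonal blocks are identity matrices. The formula
\begin{equation}\label{eq:action}
\gamma\cdot T=\rho(\gamma)\,T\,\sigma(\gamma)^{-1}
\end{equation}
defines an affine action of $\Gamma$ on $\mathbb A$.

\begin{lemma}\label{lem:criterion}
Let $\Lambda<\Gamma$. Suppose that for each $R$ only finitely many
$\gamma\in\Lambda$ satisfy $\|\rho(\gamma)\|\le R\,\|\sigma(\gamma)\|$.
Then $\Lambda$ acts properly on $\mathbb A$.
\end{lemma}

\begin{proof}
Elements of $\mathbb A$ are invertible, and
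$\rho(\gamma)=(\gamma\cdot T)\,\sigma(\gamma)\,T^{-1}$. If $T$ and
$\gamma\cdot T$ lie in a given compact set, then
$\|\rho(\gamma)\|/\|\sigma(\gamma)\|$ is bounded in terms of that set.
\end{proof}

From now on $\rho$ is the representation \eqref{eq:rho}, with the flag
\eqref{eq:flag}.

\begin{lemma}\label{lem:norms}
There is a constant $C'$ such that, for all $w\in W\setminus\{1\}$,
$$
\|\sigma(w)\|\le C'\mu(w),\qquad \mu'(w)\le C'\,\|\rho(w)\| .
$$
\end{lemma}

\begin{proof}
By \eqref{eq:coefficient}, the $\eps$-part of $\lambda(\rho(w)\alpha)$
is $\mu'(w)+\lambda(a')$, and $\lambda(a')\ge0$. This gives the second
inequality.

For the first it suffices, by \eqref{eq:mulower}, to bound
$\sigma_0(w)-1$. Let $f\in E_0$ with $\|f\|\le1$. By
Lemma~\ref{lem:rank} and \eqref{eq:a}, $|f(x)|\le2C\,a(x)$ for all
$x\in S$. The polynomial $D_j$ is linear in the variables $A_x$ and has
nonnegative coefficients. Hence its value $d_j$ at $A_x=f(x)$,
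$U_{xy}=u(x,y)$ satisfies $|d_j|\le2C\,D_j(\zeta)$. Now
\eqref{eq:iterate} with $\eps=0$, together with \eqref{eq:a}, gives
$$
\|\sigma_0(w)f-f\|\le\sum_j|d_j|\,\|b(\cdot,x_j)\|
\le4C\sum_j a(x_j)D_j(\zeta)=4C\mu(w).\qedhere
$$
\end{proof}

\subsection{The derivative dominates}

Write $\one$ for the point at which all variables equal $1$.

\begin{lemma}\label{lem:jensen}
For every nonempty reduced sequence,
$$
\frac{\mu'}{\mu}\ \ge\ \frac1{|F|}\,\log\frac{\mu}{M(\one)} .
$$
\end{lemma}

\begin{proof}
Number the variables which occur in $M$. By \eqref{eq:a} and the
inequality $c\ge u^2$, the corresponding coordinates satisfy
$\zeta_i\ge1$ and
$$
\frac{\zeta'_i}{\zeta_i}\ \ge\ \frac{\zeta_i}{|F|}\ \ge\
\frac{\log\zeta_i}{|F|}.
$$
In multi-index notation, write $\mu=\sum_\nu m_\nu\zeta^\nu$, where the
$m_\nu\ge0$ are the coefficients of $M$. Then
$$
\mu'=\sum_\nu m_\nu\zeta^\nu\sum_i\nu_i\frac{\zeta'_i}{\zeta_i}
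\ \ge\ \frac1{|F|}\sum_\nu m_\nu\,\zeta^\nu\log\zeta^\nu .
$$
Apply Jensen's inequality to the convex function $s\log s$, with weights
$m_\nu/M(\one)$. It shows that the last sum is at least
$\mu\log\big(\mu/M(\one)\big)$.
\end{proof}

\begin{lemma}\label{lem:growth}
For a reduced sequence of length $k\ge1$,
$$
M(\one)\le4^k,\qquad \mu\ge8^k .
$$
\end{lemma}

\begin{proof}
We have $0\le D_j(\one)\le1+3\sum_{i<j}D_i(\one)$. By induction,
$\sum_{j\le k}D_j(\one)\le(4^k-1)/3$, which proves the first inequality.

Call $j_1<\dots<j_h$ a {\em chain\/} if $x_{j_i}$ and $x_{j_{i+1}}$ are
remote for each $i$. The {\em height\/} of $j$ is the greatest length
$h$ of a chain ending at $j$. Suppose that $l<j$ have the same height.
Then $x_l$ and $x_j$ are not remote. They are not equal either, for
otherwise a term remote from both would lie between them. So they are
adjacent. Consequently at most $\omega$ indices have any given height,
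and there is a chain of length $h\ge k/\omega$.

Along this chain, Lemma~\ref{lem:positive} gives $D_{j_1}(\zeta)\ge L$
and $D_{j_{i+1}}(\zeta)\ge L\,D_{j_i}(\zeta)$. Hence
$\mu\ge L^h\ge8^k$.
\end{proof}

\subsection{Proof of the Reflection Theorem}

Let $w\ne1$ be represented by the reduced sequence $x_1,\dots,x_k$, and
suppose that $\|\rho(w)\|\le R\,\|\sigma(w)\|$. By
Lemmas~\ref{lem:norms} and~\ref{lem:jensen}, the ratio $\mu/M(\one)$ is
at most a constant $R'$ depending only on $R$. By Lemma~\ref{lem:growth}
and \eqref{eq:mulower},
$$
2^k\le R',\qquad \max_j a(x_j)^2\le4^kR' .
$$
The first inequality bounds $k$. The second then bounds each $a(x_j)$,
and hence each $\|b(\cdot,x_j)\|$. By Lemma~\ref{lem:rank}(2), the $x_j$
lie in a finite set depending only on $R$. So there are finitely many
such $w$, and Lemma~\ref{lem:criterion} shows that $W$ acts properly on
$\mathbb A$.

Since $\rho$ is faithful on $W$, the affine action of $W\rtimes Q$ on
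$$
\mathbb B=\mathbb A\times E[\eps]
$$
is faithful and proper on $W$. This is the first assertion.

Now let $Q$ act faithfully and properly on $\R^n$, and let $W\rtimes Q$
act on $\mathbb B\times\R^n$. This action is faithful. Let $K$ be a
compact subset. The elements $wg$, with $w\in W$ and $g\in Q$, such that
$wgK\cap K\ne\emptyset$ involve only finitely many $g$, because $Q$ acts
properly on $\R^n$. For each such $g$ there are only finitely many $w$,
because $W$ acts properly on $\mathbb B$. So $W\rtimes Q$ is affinely
proper. The converse holds because $Q$ is a subgroup. \qed

\section{Combinations}

We deduce the three parts of the Main Theorem in turn. In each case the
group in question embeds in a suitable $W\rtimes Q$.

\subsection{Graph products}

The embedding below is modeled on the one used by Davis and
Januszkiewicz \cite{DJ} for right-angled Artin groups.

Let $G$ be a graph product of affinely proper groups $G_v$. The group
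$Q=\prod_vG_v$ is affinely proper. Let $\Theta$ have vertices $(v,g)$
with $g\in G_v$, and join $(v,g)$ to $(w,h)$ exactly when $v$ and $w$
are adjacent. The group $Q$ acts on the vertices $(v,g)$ by left
multiplication through its factor $G_v$.

There is one $Q$-orbit for each vertex and each edge of the defining
graph. The stabilizer of $(v,g)$ is the normal subgroup
$N_v=\prod_{w\ne v}G_w$. The quotient $Q/N_vN_w$ is $G_v$ if $v=w$, and
is trivial otherwise. By Lemma~\ref{lem:kernel} and the Reflection
Theorem, $W\rtimes Q$ is affinely proper.

For $g\in G_v$ put
$$
\iota(g)=r_{(v,1)}\,g\,r_{(v,1)}=r_{(v,1)}\,r_{(v,g)}\,g .
$$
This is a homomorphism on each $G_v$. If $v$ and $w$ are adjacent, then
$r_{(v,1)}$ and $G_v$ commute with $r_{(w,1)}$ and $G_w$. So $\iota$
extends to a homomorphism $G\to W\rtimes Q$.

Let $1\ne\gamma\in G$. By Lemma~\ref{lem:reduced}, we can write
$\gamma=g_1\cdots g_k$ with $1\ne g_i\in G_{v_i}$, where
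$v_1,\dots,v_k$ is reduced. Let $q_i\in Q$ be the image of
$g_1\cdots g_i$, with $q_0=1$. Then
$$
\iota(\gamma)=\Big(\prod_{i=1}^k
r_{q_{i-1}(v_i,1)}\;r_{q_i(v_i,1)}\Big)\,q_k .
$$
The two vertices in the $i$th factor are distinct, since $g_i\ne1$. If a
vertex occurs in factors $i<j$, then $v_i=v_j$. Some $v_l$ with $i<l<j$
is then remote from $v_i$, and the vertices of the $l$th factor are
remote from the repeated vertex. The sequence of $2k$ vertices is
therefore reduced, and $\iota(\gamma)\ne1$ by \S\ref{sec:rep}.

Thus $G$ is affinely proper. The converse is clear, since the vertex
groups are subgroups of $G$. This proves part (1).

\subsection{Closed aspherical manifolds}

Let $Q$ be affinely proper, with a finite classifying space. Davis's
reflection trick (Theorem~\ref{thm:davis}) provides a graph $\Theta$ on
whose vertices $Q$ acts freely, with finitely many orbits of vertices
and edges. It also provides a closed aspherical manifold $M$ with
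$$
Q\ \le\ \pi_1(M)\ \le\ W\rtimes Q .
$$
As $Q$ is discrete linear, Lemma~\ref{lem:kernel} applies. Hence
$W\rtimes Q$, and with it $\pi_1(M)$, is affinely proper. The projection
$W\rtimes Q\to Q$ restricts to a retraction of $\pi_1(M)$ onto $Q$. This
proves part (2).

\subsection{Doubles}

Let $N$ be normal in $\Gamma$, and let $\Theta$ be the graph with vertex
set $\Gamma/N$ and no edges. Write $r$ for the generator of $W$
corresponding to the trivial coset. Then
$$
W\rtimes\Gamma=\big\langle\,\Gamma,\ r\ \big|\ r^2=1,\
rn=nr\ \ (n\in N)\,\big\rangle .
$$
This is also a presentation of $(\Gamma*_N\Gamma)\rtimes\Z/2$, where
$\Z/2$ exchanges the two factors. By Lemma~\ref{lem:permanence}, the
double is affinely proper if and only if $W\rtimes\Gamma$ is.

If $\Gamma$ is affinely proper and $\Gamma/N$ is discrete linear, then
$W\rtimes\Gamma$ is affinely proper by Lemma~\ref{lem:kernel} and the
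Reflection Theorem.

Conversely, suppose that $W\rtimes\Gamma$ is affinely proper. Then so is
its subgroup $\Gamma$. Realize $W\rtimes\Gamma$ as a discrete group of
matrices, and let $V$ be the linear span of the matrices $r_x$ for
$x\in\Gamma/N$. Conjugation defines a linear action of $\Gamma/N$ on
$V$. The vector $r\in V$ has trivial stabilizer and a discrete orbit.
Hence $\Gamma/N\to\GL(V)$ is injective with discrete image. This proves
part (3), and completes the proof of the Main Theorem. \qed

\medskip

The presentation above does not use normality. So the example at the end
of \S2 shows that the double of $\mathcal O\rtimes U$ along $U$ is also
affinely proper.

\subsection{Relatively special actions}

Two hyperplanes of a CAT(0) cube complex {\em osculate\/} if they are
distinct, do not cross, and are dual to edges with a common vertex. Say
that a group $K$ acts {\em specially\/} if it acts freely on the
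vertices and, for all $k\in K$ and all hyperplanes $x,y$:
\begin{itemize}
\item if $x$ and $y$ cross or osculate, then $kx\ne y$;
\item if $x$ and $y$ osculate, then $kx$ does not cross $y$.
\end{itemize}
The embedding in the next proof is that of Haglund and Wise \cite{HW},
made equivariant.

\begin{thm}\label{thm:cubes}
Let $\Gamma$ act on a CAT(0) cube complex $X$, with finitely many orbits
of hyperplanes and of crossing pairs of hyperplanes. Let $K$ be a normal
subgroup which acts specially, and suppose that $Q=\Gamma/K$ is affinely
proper. Suppose that the images in $Q$ of the hyperplane stabilizers are
normal, and that $Q/NN'$ is discrete linear for any two such images
$N,N'$. Then $\Gamma$ is affinely proper.
\end{thm}

When $Q$ is virtually polycyclic, it and all its quotients are affinely
proper. The only condition on $Q$ is then the normality of the images.

\begin{proof}
We may assume that $X$ is not a point. Let $S$ be the set of $K$-orbits
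of hyperplanes, and join two orbits if they contain crossing
hyperplanes. Specialness says that this defines a simplicial graph
$\Theta$, in which osculating hyperplanes represent remote vertices. By
Lemma~\ref{lem:kernel} and the Reflection Theorem, $W\rtimes Q$ is
affinely proper.

To an edge path assign the product of the generators of $W$
corresponding to the hyperplanes it crosses, in order. This product is
unchanged by backtracking and by pushing the path across a square. As
$X$ is simply connected, it is a function $w(o,o')$ of the endpoints.
Fix a vertex $o$. Then
$$
\gamma\longmapsto w(o,\gamma o)\cdot\gamma K
$$
is a homomorphism $\Gamma\to W\rtimes Q$ whose kernel lies in $K$.

Let $1\ne\gamma\in K$. A geodesic edge path from $o$ to $\gamma o\ne o$
crosses a nonempty sequence of distinct hyperplanes. Suppose that two of
them, $x$ and $y$, lie in the same $K$-orbit. They neither cross nor
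osculate, so some hyperplane separates them. Choose such a hyperplane
$z$ nearest to $x$. Then no hyperplane separates $x$ from $z$, so $x$
and $z$ osculate. The path crosses $z$ between $x$ and $y$. Hence the
corresponding sequence in $S$ is reduced, and $w(o,\gamma o)\ne1$. The
homomorphism is therefore injective.
\end{proof}

\appendix
\section{Some facts about affine actions and reflection groups}

We collect the standard facts used above.

\begin{lemma}\label{lem:permanence}
The class of affinely proper groups is closed under passing to
subgroups, finite direct products, and overgroups of finite index.
\end{lemma}

\begin{proof}
Only the last claim needs an argument. Let $\Gamma'<\Gamma$ have finite
index and act faithfully and properly on $\R^n$. The maps
$\phi\colon\Gamma\to\R^n$ with $\phi(h\gamma)=h\,\phi(\gamma)$ for all
$h\in\Gamma'$ form a finite-dimensional affine space, on which $\Gamma$
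acts by right translation. Evaluation at $1$ is $\Gamma'$-equivariant.
So $\Gamma'$ acts faithfully and properly, and $\Gamma$ acts properly.
Taking the product with the permutation representation on
$\R^{\Gamma/\Gamma'}$ makes the action faithful.
\end{proof}

\begin{lemma}\label{lem:reduced}
In a graph product over any simplicial graph, every nontrivial element
is a product $g_1\cdots g_k$ with $1\ne g_i\in G_{v_i}$, where the
sequence $v_1,\dots,v_k$ is reduced. In particular this holds in a
right-angled Coxeter group.
\end{lemma}

\begin{proof}
Take an expression with $k$ minimal, and consider two successive
occurrences of a vertex $v$. If every vertex between them were adjacent
to $v$, the two syllables could be brought together and merged, which
would decrease $k$.
\end{proof}

\begin{thm}[Davis {\cite{Davis}; see \cite[\S11.1]{DavisBook}}]
\label{thm:davis}
Let $Q$ have a finite classifying space. Let $P$ be a compact aspherical
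PL manifold with nonempty boundary and fundamental group $Q$, such as a
regular neighborhood of the classifying space in a Euclidean space.
Choose a flag triangulation of $\partial P$. Let $\Theta$ be the
$1$-skeleton of its preimage in the universal cover of $P$, and let $W$
be the right-angled Coxeter group of $\Theta$. Then $W\rtimes Q$ has a
subgroup of finite index which contains $Q$ and is the fundamental group
of a closed aspherical manifold.
\end{thm}

\end{document}
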